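\documentclass[11pt]{article}
\usepackage[margin=7em]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\qedsymbol}{\ensuremath{\blacksquare}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title{Crystallization of the small singular values\\ of triangular random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
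\maketitle

\begin{abstract}
We determine the local statistics of the $k$-th smallest singular value of an $n\times n$ triangular Wigner matrix, real or complex, in the whole range $1\ll k\ll n$. There is a phase transition at $k\asymp\sqrt n$. For $k\gg\sqrt n$ the limit is the sine process, so Wigner--Dyson statistics persist down to singular values of size $e^{-o(\sqrt n)}$. For $k\ll\sqrt n$ the unfolded singular values freeze on a lattice. For $k\asymp\sqrt n$ the limit is a universal one-parameter family of crossover processes. Apart from the symmetry class, the law of the entries affects only the position of the lattice, through an explicit constant involving the fourth moment. No density is assumed, so random signs are covered.
\end{abstract}

\section{Introduction and statement of the results}

\subsection{Small singular values of triangular matrices}

Let $X(n)$ be a lower triangular $n\times n$ matrix with i.i.d.\ entries of variance one. Call $\lambda_1\le\dots\le\lambda_n$ the eigenvalues of $X(n)^*X(n)$, listed in \emph{increasing} order. We recall three facts about the lower end of this spectrum.

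The empirical distribution of the $\lambda_j/n$ converges to a law on $[0,e]$ \cite{DH}. Its density is expressed through the Lambert function and blows up like $1/(x\log^2x)$ at the origin \cite{Che}. This suggests that $\log(\lambda_k/n)\approx-n/k$ for $k\ll n$.

For complex Gaussian entries, Cheliotis \cite{Che} showed that the eigenvalues have density proportional to
\begin{equation}\label{MB}
e^{-\sum_j\lambda_j}\prod_{i<j}(\lambda_i-\lambda_j)(\log\lambda_i-\log\lambda_j),
\end{equation}
a limiting case of the biorthogonal ensembles of \cite{Mut,Bor}. Forrester and Wang \cite{FW} gave a contour integral for the correlation kernel and computed its hard edge limit.

The very smallest eigenvalues behave like those of a long product of random matrices. Viswanath and Trefethen \cite{VT} computed the exponential growth rate of the condition number for Gaussian entries. For random signs, exponential growth of the underlying recursion was proved only recently, by Goldsheid and Zeitouni \cite{GZ}.

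It is natural to ask how far down random matrix statistics extend, what replaces them, and whether the answer depends on the entries. Local laws for Gram matrices with a variance profile \cite{AEK} do not reach this part of the spectrum, where the eigenvalues can be smaller than every power of $n$. We answer the three questions for all $1\ll k\ll n$.

\subsection{The three regimes}

Let $\{X_{i,j}:i\ge j\ge1\}$ be independent. The variables with $i>j$ have the law of $\xi$, and those with $i=j$ have the law of $d$. Throughout we assume the following.
\begin{itemize}
\item $\E\xi=0$ and $\E|\xi|^2=1$.
\item Either $\xi$ and $d$ are real, and we put $\beta=1$, or $\E\xi^2=0$, and we put $\beta=2$.
\item $\xi$, $d$ and $\log|d|$ have finite moments of all orders.
\end{itemize}
This includes Gaussian entries, random signs, and matrices with unit diagonal. Put
\[
b=\E|d|^2,\qquad \kappa_4=\E|\xi|^4-1-\frac2\beta,\qquad
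\gamma_0=\frac1\beta+\frac{\kappa_4}4-b,\qquad \gamma=\gamma_0+\frac12 .
\]
We unfold the spectrum with the principal branch $W$ of the Lambert function:
\[
\nu_n(\lambda):=\frac{n}{W(n/\lambda)},\qquad\text{that is,}\qquad \lambda=\nu_n e^{-n/\nu_n}.
\]
The critical limit is described by the hyperbolic Dyson Brownian motion
\begin{equation}\label{hyp}
dy^N_i=\sqrt{2/\beta}\,dB_i+\sum_{j\ne i}\frac12\coth\frac{y^N_i-y^N_j}2\,dt,\qquad y_i^N(0)=0,\qquad -N\le i\le N .
\end{equation}
This system has a unique ordered strong solution, and it has no collisions for $t>0$ \cite{GM}. We write $\mathrm{Sine}_\beta$ for the bulk limit, with intensity one, of the GOE ($\beta=1$) or the GUE ($\beta=2$).

\begin{theorem}\label{main}
Let $k=k(n)$ be integers with $k\to\infty$, $k/n\to0$ and $\tau_n:=n/k^2\to\tau\in[0,\infty]$. Put
\[
x^{(n)}_j:=\nu_n(\lambda_{k+j})-k+\gamma .
\]
\begin{enumerate}
\item If $\tau=\infty$, then $x_j^{(n)}\to j$ in probability for every $j\in\Z$.
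\item If $0<\tau<\infty$, then $(y_j^N(\tau)/\tau)_j$ converges as $N\to\infty$ to a random sequence $\Pi_{\beta,\tau}$, and $(x_j^{(n)})_j$ converges as $n\to\infty$ to the same sequence. Both limits are in the sense of finite dimensional distributions.
\item If $\tau=0$, then the point process $\sum_j\delta_{x_j^{(n)}}$ converges in distribution to $\mathrm{Sine}_\beta$.
\end{enumerate}
\end{theorem}

\begin{remark}
i) The threshold is sharp. Replacing $k$ by $k+1$ in (ii) shows that $(\Pi_{\beta,\tau}(j)-j)_j$ is stationary. So the number of its points in $[0,L]$, minus $L$, is tight as $L\to\infty$, which is false for $\mathrm{Sine}_\beta$ \cite{CL}. Thus in our range sine statistics hold if and only if $k/\sqrt n\to\infty$.

ii) For $\beta=2$, the vector $y^N(\tau)$ has the law of the spectrum of $\tau\diag(-N,\dots,N)+\sqrt\tau\,G$, where $G$ is a GUE matrix with entries of variance one \cite{JO}. Hence $\Pi_{2,\tau}$ is Johansson's determinantal process with number variance saturation \cite{Joh}. The same transition is known for products of complex Ginibre matrices, where it comes from exact formulas \cite{ABK,LWW}. For triangular matrices we have not found it in the literature even in the case \eqref{MB}, although there it should be accessible through \cite{FW}.

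iii) The constant $\gamma$ equals $1/2$ for real Gaussian entries and $0$ for random signs. These two models therefore crystallize on lattices that are half a spacing apart.
\end{remark}

\subsection{Singular vectors}

The fourth moment is visible because the singular vectors occupy only about $k$ coordinates. In the lattice regime we find their shape.

\begin{theorem}\label{vec}
Let $k\to\infty$ and $k/\sqrt n\to0$, and let $\psi_k$ be a unit eigenvector of $X(n)^*X(n)$ for $\lambda_k$. Then $\sum_{a}|\psi_k(a)|^2\delta_{(n-a)/k}$ converges weakly, in probability, to the measure $xe^{-x}dx$ on $[0,\infty)$.
\end{theorem}

\begin{remark}
We build the matrix one row at a time, as is done for Gaussian entries in \cite{VT,FW}. The main tool is the motion of the real level curves of the resolvent trace (Section \ref{secreal}). It is controlled uniformly in the number of rows and without any assumption on the current spectrum. Several other ideas are borrowed. The local law uses characteristics, as in \cite{HL}. Recovering particles from the poles of a Stieltjes transform follows \cite{HZ}, and the treatment of collisions follows \cite{GM}. Coupling Dyson Brownian motions by a common noise goes back to \cite{BEYY}; see \cite{Tsai} for infinite systems. The weighted distance of Section \ref{seccomp} is a relative of the observable in \cite{Bou}. The last step of (iii) uses the main theorem of \cite{LSY}.
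\end{remark}

\textbf{Orientation:} Sections \ref{secrow} and \ref{secreal} contain the basic estimates. Theorems \ref{main}(i) and \ref{vec} are proved in Section \ref{seclat}. Sections \ref{secloc} and \ref{secdyn} give a local law and the limiting dynamics, from which Theorem \ref{main}(ii), (iii) are deduced in Section \ref{seccomp}.

\section{Adding a row}\label{secrow}

Let $A_m=X(m)^*X(m)$, and write row $m+1$ as $r=(x,d)$ with $x\in\CC^m$. For $|\Im\zeta|<\pi$ define
\[
R_m(\zeta)=e^\zeta(A_m+e^\zeta)^{-1},\qquad v_m=e^\zeta+\tr R_m,\qquad F_m=e^\zeta+|d|^2+xR_mx^* .
\]
In particular $v_0=e^\zeta$. We usually drop the index $m$ and write $+$ for $m+1$. Primes are derivatives in $\zeta$. The eigenvalues of $R$ are $R_j$, and its diagonal entries are $R_{aa}$.

Since $A_+=(A\oplus0)+r^*r$, we have $\det(A_++e^\zeta)=F\det(A+e^\zeta)$. With $\tilde R=R\oplus1$, logarithmic differentiation and the Sherman--Morrison formula give
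\begin{equation}\label{rec}
v_+=v+\frac{F'}F,\qquad R_+=\tilde R-\frac{\tilde Rr^*r\tilde R}F .
\end{equation}
Also $R'=R(1-R)$, $R''=R'(1-2R)$ and $\tr R^2=v-v'$.

We write $\|\cdot\|$, $\|\cdot\|_1$, $\|\cdot\|_2$ for the operator, trace and Hilbert--Schmidt norms. Let $\eta=\pi-|\Im\zeta|$ and $\varrho=|e^\zeta|+\|R'\|_1$. We have $\Im R_j=|R_j'|\sin\Im\zeta$ and $|R_j|^2=\Re R_j-|R_j'|\cos\Im\zeta$. Hence
\begin{equation}\label{ward}
\Im v=\varrho\sin\Im\zeta,\qquad \|R\|_2^2\le|v|+\varrho,\qquad\text{and clearly}\quad \|R\|\le C/\eta .
\end{equation}
The logarithmic derivatives of $R_j$ and $R_j'$ are $O(1/\eta)$. So $|R_j|$ and $|R_j'|$ change by bounded factors on the disc of radius $\eta/2$ around $\zeta$. We refer to this as \emph{comparability}.

Let $\E_m$ and $\PP_m$ denote conditioning on the first $m$ rows. If $c$ depends only on these rows, we write $Y\prec c$, or $Y=O_\prec(c)$, when $\E_m|Y|^p\le C_pc^p$ for all $p$. Put $Q(B)=xBx^*-\tr B$. For matrices $B,\hat B$ that depend only on the first $m$ rows,
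\begin{align}
Q(B)&\prec\|B\|_2,\label{q1}\\
\E_mQ(B)Q(\hat B)&=\frac2\beta\tr B\hat B+\kappa_4\sum_aB_{aa}\hat B_{aa}\qquad(B\text{ symmetric if }\beta=1),\label{q2}\\
|\E_mQ(B)Q(\hat B)^2|&\le C\|B\|_1\|\hat B\|\|\hat B\|_2+C\Big|\sum_{a,a'}\hat B_{aa}B_{aa'}\hat B_{a'a'}\Big|.\label{q3}
\end{align}
The first is Lemma B.26 of \cite{BS}, and the others come from expanding in cumulants. In \eqref{q3}, up to transposes, the terms other than the displayed sum are $\tr B\hat B^2$, $\sum B_{aa}(\hat B^2)_{aa}$, $\sum\hat B_{aa}(B\hat B)_{aa}$, $\sum B_{aa'}\hat B_{aa'}^2$, $\sum B_{aa}\hat B_{aa'}\hat B_{a'a'}$ and $\sum B_{aa}\hat B_{aa}^2$. Each is at most $\|B\|_1\|\hat B\|\|\hat B\|_2$ in modulus.

For real $\zeta$ we have $0\le R'\le R\le1$ and $|R_j''|,|R_j'''|\le R_j'$, and $v$ increases from $0$ to $\infty$. It is a smoothed version of $\cN(\zeta):=\#\{j:\log\lambda_j(A)\le\zeta\}$. Indeed, let $\mu=e^\zeta\delta_0+\sum_jR_j'\delta_{R_j}$, a measure on $[0,1]$ of mass $v'$. Let $\phi(q)=1/q$ for $q\ge1/2$ and $\phi(q)=-1/(1-q)$ for $q<1/2$. One checks term by term that
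\begin{equation}\label{mu}
v(\zeta+t)-v(\zeta)=\int\frac{(e^t-1)\,\mu(dq)}{1+(e^t-1)q},\qquad \cN(\zeta)-v(\zeta)=\int\phi\,d\mu .
\end{equation}

\begin{lemma}\label{count}
Let $\zeta$ be real.
\begin{enumerate}
\item $|\cN(\zeta)-v(\zeta)|\le2v'(\zeta)\le4(v(\zeta+1)-v(\zeta))$.
\item If, along a sequence of functions $v$, points $\zeta$ and numbers $\delta>0$, we have $\delta(v(\zeta+t)-v(\zeta))\to t$ for every $t\in\R$, then $\delta(\cN(\zeta)-v(\zeta))\to0$.
\item $v'\ge\{v\}(1-\{v\})$, where $\{v\}$ is the fractional part.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is immediate from \eqref{mu}. The first integral in \eqref{mu} is a Stieltjes transform, so in (ii) the measures $\delta\mu$ converge weakly to Lebesgue measure on $[0,1]$. Now use $\int_0^1\phi=0$. For (iii), note that $v$ and $v'$ are the mean and the variance of an integer valued variable, namely a sum of independent Bernoulli$(R_j)$ variables and a Poisson$(e^\zeta)$ variable.
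\end{proof}

Parts (i) and (ii) use only \eqref{mu}, so they will also apply to infinite configurations.

\section{Level curves on the real axis}\label{secreal}

Fix a large real number $u$, and define $\zeta_m(u)\in\R$ by $v_m(\zeta_m(u))=u$. In this section, unless an argument is shown, quantities with index $m$ are evaluated at $\zeta=\zeta_m(u)$, and those with index $+$ at $\zeta_{m+1}(u)$. No constant depends on $m$ or $u$. Put
\[
\Delta=\zeta_m(u)-\zeta_{m+1}(u),\qquad \sigma=\frac{R'}{v'},\qquad \alpha=\frac{v''}{v'}=1-2\tr\sigma R .
\]
Then $\sigma\ge0$, $\tr\sigma\le1$, $|\alpha|\le1$ and $v'\le u$. By \eqref{q1},
\begin{gather*}
\omega:=\frac{F'}{v'}=1+Q(\sigma)\prec1,\qquad \omega_2:=\frac{F''}{v'}=\alpha+Q(\sigma(1-2R))\prec1,\\
\Xi:=F-u=|d|^2+Q(R)\prec\sqrt u .
\end{gather*}
These bounds hold however small or large $v'$ is.

\begin{lemma}\label{step}
$0\le\Delta\prec1/u$.
\end{lemma}

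\begin{proof}
Since $v_{m+1}\ge v_m$ on $\R$, we have $\Delta\ge0$. Fix $t>0$, and put $\hat\zeta=\zeta-t$, $D=u-v(\hat\zeta)$ and $\bar\omega=(F(\zeta)-F(\hat\zeta))/D$. Then $\bar\omega\prec1$ uniformly in $t$. By \eqref{rec}, the event $\Delta>t$ is the event $F'(\hat\zeta)>DF(\hat\zeta)$. As $F'\le F$, it is empty unless $D<1$. In that case $F(\hat\zeta)\ge u/2$ outside an event of probability $C_pu^{-p}$.

The identity $R'(\hat\zeta)=(R(\zeta)-R(\hat\zeta))(R(\hat\zeta)+(e^t-1)^{-1})$, together with $R(\hat\zeta)\le1$ and $\|R(\zeta)-R(\hat\zeta)\|\le D$, gives
\[
\frac{F'(\hat\zeta)}D\le\frac{\bar\omega}{e^t-1}+\min\{\bar\omega,\,F(\hat\zeta)-|d|^2\}.
\]
So $\Delta>t$ forces both $\bar\omega>(1-e^{-t})F(\hat\zeta)$ and $\bar\omega>(e^t-1)|d|^2$. The first inequality gives $\PP_m(\Delta>t)\le C_p(u\min\{t,1\})^{-p}$. The second gives $\PP_m(\Delta>t)\le C_pt^{-p}$ for $t\ge1$, by the assumption on $\log|d|$. Since $p$ is arbitrary, $\PP_m(\Delta>t)\le C_p(ut)^{-p}$ for all $t$ and $p$.
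\end{proof}

We will expand \eqref{rec} in powers of $\Delta$ and $\Xi/u$. Two observations justify this. First, by comparability and Cauchy's formula, the bounds $\prec$ that we use for quadratic forms at $\zeta$ hold also for the supremum over $[\zeta-1,\zeta]$ of these forms and their derivatives. Second, the event that $\Delta>1$, or that a denominator differs from its leading term by more than half, has conditional probability $O(u^{-p})$ for every $p$. On that event we use Lemma \ref{step} and the bounds $0\le R_+\le\tilde R$, $\tr\sigma_+\le1$, $v_+'\le u$. For example, the equation $v_+=u$ becomes
\begin{equation}\label{impl}
\Delta-\frac\alpha2\Delta^2=\frac{\omega-\omega_2\Delta}{u+\Xi}+O_\prec\Big(\frac{1+v'}{u^3}\Big),
\qquad\text{so that}\qquad \Delta=\frac\omega u+O_\prec(u^{-3/2}).
\end{equation}

\subsection{The profile of the resolvent}

Let $\Theta_m=\diag\big((1-1/u)^{m-a}\big)_{1\le a\le m}$.

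\begin{proposition}\label{prof}
Let $0\le B\le1$ be a deterministic $m\times m$ matrix. Then
\begin{equation}\label{pa}
\|\tr B(R_m-\Theta_m)\|_{L^p}\le C_pu^{-1/2}\min\{\tr B,u\}.
\end{equation}
If $m\ge u^{3/2}$, then also
\begin{equation}\label{pb}
\|v_m'\|_{L^p}\le C_pu^{1/2},\qquad \|\tr B(\sigma_m-\partial_u\Theta_m)\|_{L^p}\le C_pu^{-1/2}.
\end{equation}
\end{proposition}

\begin{proof}
Consider the step from $l$ to $l+1\le m$, with $B$ restricted to its top left corner. Let $Y=\tr BR$, $\tilde Y=Y+B_{l+1,l+1}$ and $G=r\tilde RB\tilde Rr^*\prec\tilde Y$. By \eqref{rec} and \eqref{impl},
\[
Y_+=\tilde Y-\frac1u(\omega\tr BR'+G)+O_\prec(u^{-3/2}\tilde Y).
\]
Since $R'+R^2=R$, the bracket has conditional mean $Y+bB_{l+1,l+1}$. On the other hand, $\Theta_{l+1}=(1-1/u)\Theta_l\oplus1$. So at each step $\tr B(R-\Theta)$ is multiplied by $1-1/u$, and it receives a martingale difference $O_\prec(\tilde Y/u)$ and a drift $O(u^{-3/2}\tilde Y+B_{l+1,l+1}/u)$. As $\tilde Y\le\min\{\tr B,u+1\}$, summing the geometric series and using Burkholder's inequality gives \eqref{pa}.

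Differentiating the first identity in \eqref{rec} gives, off the exceptional event,
\begin{equation}\label{vp}
\frac{v_+'}{v'}=1+\frac{\omega_2-\alpha\omega}u-\frac{v'\omega^2}{u^2}+O_\prec(u^{-3/2}).
\end{equation}
Here $\E_l(\omega_2-\alpha\omega)=0$ and $\E_l\omega^2\ge1$. By Jensen's inequality, $a_l:=\|v_l'/u\|_{L^p}$ satisfies
\[
a_{l+1}^p\le a_l^p\big(1-pa_l/u+C_pu^{-3/2}\big)+C_pu^{-p-2}.
\]
Take $C'$ large. If $a_l\ge C'u^{-1/2}$, this gives $1/a_{l+1}\ge1/a_l+1/(2u)$. Otherwise it gives $a_{l+1}\le2C'u^{-1/2}$. Hence
\begin{equation}\label{al}
a_l\le\max\{2u/l,\,2C'u^{-1/2}\},
\end{equation}
which contains the first part of \eqref{pb}.

Finally let $Z=\tr B\sigma$. We have $G'\prec v'$, $\E_lG'=2\tr BRR'$ and $G=\tr BR^2+O_\prec(\sqrt u)$. Differentiating the second identity in \eqref{rec} gives, off the exceptional event,
\[
\frac{\tr BR_+'}{v'}=Z-\frac1u\Big(\omega\tr B\sigma(1-2R)+\frac{G'}{v'}\Big)+\frac{\omega\tr BR^2}{u^2}+O_\prec(u^{-3/2}).
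\]
The bracket has conditional mean $Z$, and $\tr BR^2=Y+O(v')$. Dividing by \eqref{vp}, we get
\[
Z_+-Z\prec\frac1u,\qquad \E_lZ_+=\Big(1-\frac1u\Big)Z+\frac Y{u^2}+O\Big(\frac{v'}{u^2}+u^{-3/2}\Big).
\]
Compare this with $\partial_u\Theta_{l+1}=\big((1-1/u)\partial_u\Theta_l+\Theta_l/u^2\big)\oplus0$, and sum as before using \eqref{pa} and \eqref{al}. The steps $l<m/2$ have exponentially small weight. This proves the second part of \eqref{pb}.
\end{proof}

Let $\theta$ be the vector $(R_{aa})_a$, and define the bounded random variable
\[
\mathcal E_m(u)=\Big|\sum_a\sigma_{aa}R_{aa}-\frac14\Big|+\Big|\frac{|\theta|^2}u-\frac12\Big|+\sum_a\sigma_{aa}^2+\frac{\theta^T\sigma\theta+v'}u+u^{-1/2}.
\]

\begin{lemma}\label{que}
If $m\ge u^{3/2}$, then $\E\,\mathcal E_m(u)\le Cu^{-1/4}$.
\end{lemma}

\begin{proof}
All bounds here are in $L^p$. Apply Proposition \ref{prof} to the projection on the coordinates $a<m-u\log^2u$. Summed over these coordinates, $\sigma_{aa}$ is $O(u^{-1/2})$ and $R_{aa}$ is $O(u^{1/2})$. Apply it next to each of the remaining coordinates. By a union bound, the maxima of $\sigma_{aa}$ and $|R_{aa}-\Theta_{aa}|$ over them are $O(u^{-1/3})$. With $\theta^0=(\Theta_{aa})_a$, it follows that
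\[
\sum\sigma_{aa}^2=O(u^{-1/3}),\qquad\sum\sigma_{aa}R_{aa}=\tr\Theta\sigma+O(u^{-1/3}),\qquad|\theta-\theta^0|^2=O(u^{1/2}).
\]
Now $|\theta^0|^2=u/2+O(1)$ and $\tr\Theta\,\partial_u\Theta=1/4+O(1/u)$, while $\|\partial_u\Theta\|\le C/u$. We conclude by applying \eqref{pb} to $B=\Theta$ and to the projection on $\theta^0$.
\end{proof}

\subsection{The motion of a level curve}

Define
\[
J_m(u)=\Big(\frac12-\frac1\beta\Big)v'+\frac{\tr(R')^2}{\beta v'} .
\]
Since $\partial_u=(v')^{-1}\partial_\zeta$,
\[
\partial_uJ=\Big(\frac12-\frac1\beta\Big)\alpha+\frac2\beta\tr\sigma^2(1-2R)-\frac\alpha\beta\tr\sigma^2 .
\]
Using also $\tr(R')^2/v'\le\|R'\|\le\min\{v',1/4\}$, we find for both values of $\beta$ that
\begin{equation}\label{J}
|\partial_uJ|\le4,\qquad |J|\le v'/2,\qquad J\le1/8 .
\end{equation}

\begin{proposition}\label{drift}
We have
\begin{equation}\label{dr}
\E_m\Delta=\frac1u+\frac{\gamma_0-\partial_uJ_m(u)+O(\mathcal E_m(u))}{u^2},
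\end{equation}
and
\begin{equation}\label{rig}
\Big\|\max_{l\le m}\Big|\zeta_l(u)-\log u+\frac lu\Big|\Big\|_{L^p}\le C_p\Big(\frac m{u^2}+\frac{\sqrt m}u\Big).
\end{equation}
\end{proposition}

\begin{proof}
Solving \eqref{impl} to the next order gives
\[
\Delta=\frac\omega u-\frac{\omega\Xi}{u^2}+\frac{\omega\Xi^2}{u^3}+\frac{\alpha\omega^2/2-\omega\omega_2}{u^2}+O_\prec\Big(u^{-5/2}+\frac{v'}{u^3}\Big).
\]
By \eqref{q2}, \eqref{q3} and $\tr R^2=u-v'$, we have, up to errors $O(\mathcal E_m)$,
\begin{gather*}
\E_m\omega\Xi=b+\frac{1-\alpha}\beta+\frac{\kappa_4}4,\qquad \frac1u\E_m\omega\Xi^2=\frac2\beta+\frac{\kappa_4}2,\\
\E_m\Big(\frac{\alpha\omega^2}2-\omega\omega_2\Big)=-\frac\alpha2+\frac\alpha\beta\tr\sigma^2-\frac2\beta\tr\sigma^2(1-2R).
\end{gather*}
Adding up gives \eqref{dr}. In particular $\E_m\Delta=1/u+O(u^{-2})$. Since $\zeta_0(u)=\log u$, Lemma \ref{step} and Burkholder's inequality give \eqref{rig}.
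\end{proof}

\section{The lattice regime. Proof of Theorems \ref{main}(i) and \ref{vec}}\label{seclat}

Let $\ell_m=\log(k-\gamma)-m/(k-\gamma)$. For $\nu/k\to1$, the derivative of $\log\nu-n/\nu$ is $(1+o(1))\tau_n$. Thus in all three regimes
\begin{equation}\label{unf}
x_j^{(n)}=(1+o(1))\frac{\log\lambda_{k+j}-\ell_n}{\tau_n}
\end{equation}
whenever one side stays bounded.

Assume now that $\tau_n\to\infty$. For $j\in\Z$, $t\in[0,1]$ and $m=\lfloor tn\rfloor$, put
\[
Y_j(t)=\frac1{\tau_n}\Big(\int_{k+j-1}^{k+j}\zeta_m(u)\,du-\ell_m\Big),\qquad
I_j(t)=-\int_0^tJ_{\lfloor t'n\rfloor}(k+j)\,dt' .
\]
Below, $o(1)$ denotes a quantity that tends to zero in probability, uniformly in $t$. Sum \eqref{dr} over $m$ and integrate over $u$. The martingale part contributes $O(\tau_n^{-1/2})$, and the errors are negligible by Lemma \ref{que}. Hence
\begin{equation}\label{Y}
Y_j(t)=jt-I_j(t)+I_{j-1}(t)+o(1).
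\end{equation}
The gaps $g_j=Y_{j+1}-Y_j\ge0$ therefore satisfy
\begin{equation}\label{g}
g_j(t)=t+2I_j(t)-I_{j+1}(t)-I_{j-1}(t)+o(1).
\end{equation}
By \eqref{J}, the time derivatives satisfy $|\dot I_j-\dot I_{j-1}|\le4$ and $\dot I_j\ge-1/8$.

\smallskip
\noindent\textsc{Claim}: If $\tau_ng_j(t)>4$, then $|\dot I_j(t)|\le2/(\tau_ng_j(t)-4)$.

\smallskip
\noindent\textsc{Proof of the claim}: Let $q=k+j$ and $V(u)=v_m'(\zeta_m(u))$, so that $\partial_u\zeta_m=1/V$. By Lemma \ref{count}(iii),
\begin{equation}\label{mid}
\Big|\int_{q-1}^q\zeta_m(u)\,du-\zeta_m(q-\tfrac12)\Big|\le\int_0^1\Big|\log\frac u{1-u}\Big|\,du\le2 .
\end{equation}
For $|u-q|\le1/2$ the same lemma gives $2V(u)\ge|u-q|$. Also $V(u)\ge V(q)-|u-q|$, because $|\partial_uV|=|\alpha|\le1$. So $V(u)\ge V(q)/3$ on this interval, and $\tau_ng_j\le4+3/V(q)$. Now use $|J|\le V/2$.

\smallskip
We next apply a maximum principle. Fix $j$ and $\eps>0$, and let
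\[
M(t)=\max_{|i|\le17}\big(I_{j+i}(t)-ti^2/4\big).
\]
Since $|I_{j+i}(t)-I_j(t)|\le4|i|t$, every maximizer has $|i|\le16$, and $I_j(t)\le M(t)\le I_j(t)+16t$. Comparing a maximizer $i$ with its two neighbors and using \eqref{g}, we get $g_{j+i}(t)\ge t/2-o(1)$. By the claim, $\dot M\le o(1)$ almost everywhere on $[\eps,1]$. Hence, for every $j$ and $t\in[\eps,1]$,
\[
I_j(t)-I_j(\eps)\le16\eps+o(1).
\]
We also know that $I_j(t)-I_j(\eps)\ge-t/8$. Inserting both bounds in \eqref{g} gives
\[
g_j(t)\ge g_j(t)-g_j(\eps)\ge3t/4-33\eps-o(1).
\]
As $\eps$ is arbitrary, $g_j(t)\ge3t/4-o(1)$. By the claim again, $\dot I_j=o(1)$ on $[\eps,1]$ for every $\eps>0$. Since $|I_j(\eps)-I_{j-1}(\eps)|\le4\eps$, relation \eqref{Y} gives $Y_j(1)\to j$. By \eqref{mid},
\[
\zeta_n(k+j-\tfrac12)=\ell_n+\tau_n(j+o(1)).
\]

On the interval from $\zeta_n(k+j-\frac12)$ to $\zeta_n(k+j+\frac12)$ the function $v_n$ increases by $1$. So every subinterval of length $\eps\tau_n$ contains a point where $v_n'\le1/(\eps\tau_n)$. At such a point $\cN=k+j$, by Lemma \ref{count}(i). It follows that $\log\lambda_{k+j}=\ell_n+\tau_n(j+o(1))$. With \eqref{unf}, this proves Theorem \ref{main}(i).

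For Theorem \ref{vec}, let $\zeta=\zeta_n(k-\frac12)$, and take points $\zeta^-<\zeta<\zeta^+$ of the kind just described, with $\cN(\zeta^-)=k-1$ and $\cN(\zeta^+)=k$. Each $R_j'$ is unimodal with peak at $\log\lambda_j$. Therefore
\[
e^\zeta+\sum_{j\ne k}R_j'(\zeta)\le v_n'(\zeta^-)+v_n'(\zeta^+)\to0,
\]
whereas $v_n'(\zeta)\ge1/4$ by Lemma \ref{count}(iii). So at the level $u=k-\frac12$ we have $\|\sigma_n-\psi_k\psi_k^*\|_1\to0$ in probability. Apply \eqref{pb} to $B=\diag(f((n-a)/k))$, with $0\le f\le1$ continuous. As $\tr B\,\partial_u\Theta_n\to\int_0^\infty f(x)xe^{-x}dx$, the theorem follows. \qed

\section{A local law down to $e^{-o(\sqrt n)}$}\label{secloc}

In this section $\tau=0$, so we may assume $n\le k^2$. We now follow deterministic complex curves.

\begin{proposition}\label{local}
Let $u=u(n)\in\CC$ and $m_1=m_1(n)\le n$ satisfy $u/k\to1$ and $m_1/n\to1$. Put
\[
\zeta_m=\log u-\frac mu,\qquad \eta_m=\pi-|\Im\zeta_m|,\qquad \rho_m=\frac{k^2}{m+k},\qquad \Lambda_m=(\rho_m\eta_m)^{1/4},
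\]
and suppose that $\rho_{m_1}\eta_{m_1}\to y\in[1,\infty)$. Then for every $p$,
\[
\limsup_{n\to\infty}\PP\big(|v_m(\zeta_m)-u|>\Lambda_m/\eta_m\text{ for some }m\le m_1\big)\le C_py^{-p}.
\]
\end{proposition}

\begin{proof}
We may assume that $y$ is large. The hypotheses give $|\Im u|\sim\pi k^2/n$ and $|\Im\zeta_m|\sim\pi(m+k)/n$. Thus $\eta_m$ decreases by $(1+o(1))\pi/n$ at each step. Moreover $\rho_m\le k$ and $k\eta_m\to\infty$, uniformly in $m\le m_1$. Let
\[
e_m=v_m(\zeta_m)-u,\qquad f_m=v_m'(\zeta_m)-\frac{u^2}{m+u},\qquad \eps_m=\frac{\rho_m}{k^2\eta_m}=\frac1{(m+k)\eta_m}.
\]
Then $e_0=f_0=0$. We stop at the first $m$ for which $|e_m|>\Lambda_m/\eta_m$ or $|f_m|>\Lambda_m^2/\eta_m^2$.

\smallskip
\noindent 1. \textsc{Bounds before stopping}. We have $|e|\le\rho\Lambda^{-3}$, so $|v|\asymp k$. We claim that $\varrho\le C\rho/\eta$. If $|\Im\zeta|\ge\pi/3$, then $|\Im u|\asymp\rho$, and this follows from \eqref{ward}. Otherwise $e^\zeta$ and all the $R_j'$ have arguments in $[-\pi/3,\pi/3]$, so $\varrho\le2|v'|\le C\rho$. By \eqref{ward}, comparability and Cauchy's formula, within distance $\eta/4$ of $\zeta_m$ we get
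\[
|v^{(j)}|\le C_j\rho\eta^{-j}\ \ (j\ge1),\qquad \|R\|_2^2\le C(k+\rho/\eta),\qquad \|R'\|_2^2\le C\rho\eta^{-3}.
\]
Let $H=(F-v)/v$, so that $v_+=v+v'/v+H'/(1+H)$. At the point $\zeta_{m+1}$, relations \eqref{q1} and \eqref{q2} give, for $j=1,2$,
\[
H\prec(k^{-1}+\eps)^{1/2},\qquad H^{(j)}\prec\eps^{1/2}\eta^{-j},\qquad |\E_mH^{(j)}|+|\E_mHH^{(j)}|\le C\eps\eta^{-j}.
\]
For the last bound we used $|\E_mQ(R)Q(R^{(j)})|\le C\|R\|\|R^{(j)}\|_1\le C\rho\eta^{-j-1}$.

Since $\sum_{m\le m_1}(k^{-1}+\eps_m)^3\to0$, we may discard the event that $|H|>1/2$ at some step before stopping. Write $(1+H)^{-1}=1-H+O(|H|^2)$, and note that $k^{-1}\le C\eps^{1/2}$. Then for $j=1,2$,
\[
(\log(1+H))^{(j)}=\mathfrak m_j+O_\prec(\eps\eta^{-j}),
\]
where $\mathfrak m_j\prec\eps^{1/2}\eta^{-j}$ is a martingale difference.

\smallskip
\noindent 2. \textsc{The recursions}. Taylor expansion from $\zeta_m$ to $\zeta_{m+1}=\zeta_m-1/u$ gives
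\begin{align*}
v_{m+1}(\zeta_{m+1})&=v+v'\Big(\frac1v-\frac1u\Big)+\mathfrak m_1+O_\prec(\eps\eta^{-1}),\\
v_{m+1}'(\zeta_{m+1})&=v'+v''\Big(\frac1v-\frac1u\Big)-\frac{(v')^2}{v^2}+\mathfrak m_2+O_\prec(\eps\eta^{-2}),
\end{align*}
with the right sides evaluated at $\zeta_m$. Before stopping, $|ef|/k^2$ and $|v'e^2|/k^3$ are $O(\eps\eta^{-1})$. Likewise $|f|^2/k^2$, $|v''e|/k^2$ and $|(v')^2e|/k^3$ are $O(\Lambda\eps\eta^{-2})$. Therefore
\[
e_+=\Big(1-\frac1{m+u}\Big)e+\mathfrak m_1+O_\prec\Big(\frac\eps\eta\Big),\qquad
f_+=\Big(1-\frac2{m+u}\Big)f+\mathfrak m_2+O_\prec\Big(\frac{\Lambda\eps}{\eta^2}\Big).
\]

\smallskip
\noindent 3. \textsc{Summation}. The products of the damping factors from time $l$ to time $m$ telescope, and they are at most $C(l+k)/(m+k)$ in modulus. Comparison with integrals shows that, for $1\le j\le4$,
\[
\sum_{l<m}\frac{l+k}{m+k}\,\frac{\eps_l}{\eta_l^j}=\frac1{m+k}\sum_{l<m}\eta_l^{-j-1}\le\frac C{\eta_m^j},\qquad
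\sum_{l<m}\frac{l+k}{m+k}\,\frac{\Lambda_l\eps_l}{\eta_l^2}\le\frac{C\Lambda_m}{\eta_m^2}.
\]
Consider the block of times on which $2^i\le\Lambda_m<2^{i+1}$. On it, $m+k$ and $\eta_m$ vary by bounded factors. Divide each recursion by the product of its damping factors, and apply Burkholder's maximal inequality. The maxima of $\eta|e|$ and $\eta^2|f|/\Lambda$ over the block, up to and including the stopping time, are then bounded in $L^p$. So we stop in this block with probability at most $C_p2^{-ip}$. Only blocks with $2^i\ge y^{1/4}/4$ occur, and summing over them finishes the proof.
\end{proof}

\section{The limiting dynamics}\label{secdyn}

From now on $\tau<\infty$. We follow the spectrum in a moving frame.

\smallskip
\noindent\emph{Case} (C), $\tau>0$. Let $h=1$, $c=k-\gamma$, $\ell_m=\log c-m/c$ and $t=m/k^2\in(0,\infty)$. Put $\mathbb D=\{0<\Im w<2\pi\}$ and $\varphi(x)=\frac12\coth(x/2)$.

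\smallskip
\noindent\emph{Case} (S), $\tau=0$. Let $h=\tau_n$. By Rouch\'e's theorem, the equation
\[
\log u_*-n/u_*=\log(k-\gamma)-n/(k-\gamma)-\ii\pi
\]
has a solution $u_*=k-(\ii\pi+o(1))/h$. Let $\ell_m=\Re(\log u_*-m/u_*)$ and $1/c=\Re(1/u_*)$. Then $h(u_*-c)\to-\ii\pi$. Let $t=(m-n)/(hk)^2\in(-\infty,0]$, and put $\mathbb D=\{\Im w>0\}$ and $\varphi(x)=1/x$.

\smallskip
In both cases $c/k\to1$, $\ell_{m+1}=\ell_m-1/c$, and $\ell_n$ is as in \eqref{unf}. One row takes time $\Delta t=(hk)^{-2}\to0$. Define
\[
s^n_t(w)=h\big(v_m(\ell_m-\ii\pi+hw)-c-\gamma_0\big).
\]
This function is meromorphic and real on $\R$. Each eigenvalue $\lambda$ of $A_m$ contributes a pole of residue $1$ at $(\log\lambda-\ell_m)/h$.

\begin{proposition}\label{mp}
The processes $s^n$ are tight for locally uniform convergence in $t$ and $w\in\mathbb D$, with continuous limits. Every limit $s$, with poles $y_j(t)$ counted with multiplicity, satisfies
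\begin{equation}\label{burg}
ds=\Big(-ss'+\Big(\frac1\beta-\frac12\Big)s''\Big)dt+dM,
\end{equation}
where the $M(w)$ are local martingales and, for $w,\hat w$ in $\mathbb D$ or its reflection in $\R$,
\[
d\langle M(w),M(\hat w)\rangle=\frac2\beta\sum_j\varphi'(w-y_j)\varphi'(\hat w-y_j)\,dt .
\]
In case (S), for all $t_1\le0$ and $\Im w=y\ge1$,
\begin{equation}\label{LL}
\PP\big(|s_t(w+\ii\pi(t_1-t))+\ii\pi|>y^{-3/4}\text{ for some }t\le t_1\big)\le C_py^{-p}.
\end{equation}
\end{proposition}

\begin{proof}
Fix a compact time interval.

\smallskip
\noindent 1. \textsc{A priori bounds}. In case (C), apply \eqref{rig} at the levels $k\pm U$ with $U$ large. With probability close to one, $|v_m(\ell_m\pm1)-k|\le U$ throughout the interval. By Lemma \ref{count}(i) and comparability, $s^n_t$ is then bounded on compact subsets of $\mathbb D$.

In case (S), apply Proposition \ref{local} with $u=u_*+w+\ii\pi t_1$ and with $m_1$ corresponding to $t_1$. In our variables the curve $\zeta_m$ is $w+\ii\pi(t_1-t)+o(1)$. So the proposition gives \eqref{LL} for every limit. It also bounds $s^n_t$ at one point, for all times in the interval. Since $\Im s^n_t\le0$ for $0<\Im w<\pi/h$, the Schwarz lemma bounds $s^n_t$ on compact sets.

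After stopping, we may therefore assume in both cases that $s^n_t$ is locally bounded. By \eqref{ward},
\[
\|R\|\le C/h,\qquad\|R'\|_1\le C/h^2,\qquad\|R\|_2^2\le C(k+h^{-2}).
\]

\smallskip
\noindent 2. \textsc{The non-Gaussian terms}. We claim that, for each $t$ and $w$, in probability,
\begin{equation}\label{nonG}
h^4\sum_a|R'_{aa}|^2\to0,\qquad h^3\sum_aR_{aa}R'_{aa}-\frac{h(s^n)'}4\to0,\qquad \frac hk\sum_aR_{aa}^2-\frac h2\to0,
\end{equation}
and that in case (C) also $k^{-1}\theta^TR'\theta\to0$.

In case (C), Lemma \ref{que} gives these limits at the real points $\zeta_m(k+q)$, for rational $q\in[0,1]$. These points stay at bounded distance from $\ell_m$, and they stay apart from each other because $v'$ is bounded. The first limit extends to all $w$ by comparability. The other three expressions are analytic and locally bounded, so they extend by Vitali's theorem.

In case (S), the third limit is clear from the bound on $\|R\|_2$. Separating the eigenvalues with $|\log\lambda-\ell_m|\le1$ from the others gives
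\[
h|R_{aa}|+h^2|R'_{aa}|\le Ch+CR'_{aa}(\ell_m).
\]
So for the first two limits it suffices to show $\max_aR'_{aa}(\ell_m)\to0$. Let $u_\pm=(1\pm\eps)k$. By \eqref{rig} and $n/k\to\infty$, we have $\zeta_m(u_-)\le\ell_m<\ell_m+1\le\zeta_m(u_+)$ with probability tending to one. Then
\[
R'_{aa}(\ell_m)\le2\big(R_{aa}(\zeta_m(u_+))-R_{aa}(\zeta_m(u_-))\big).
\]
By \eqref{pa} and a union bound over $a\le k^2$, this is at most $C\eps+o(1)$. The claim follows.

\smallskip
\noindent 3. \textsc{One step}. Write $s$ for $s^n_t$, and let $H$ be as in Section \ref{secloc}. The increment of $s(w)$ is
\[
h\Big(v+\frac{v'}v\Big)\Big(\zeta-\frac1c\Big)-hv(\zeta)+\frac{hH'}{1+H}\Big(\zeta-\frac1c\Big),\qquad\zeta=\ell_m-\ii\pi+hw .
\]
We have $v-c=\gamma_0+s/h$, $v'=s'/h^2$ and $v''=s''/h^3$. By Taylor's formula, the first two terms add up to
\begin{equation}\label{det}
\Delta t\big(-ss'-h\gamma_0s'-s''/2+o(1)\big).
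\end{equation}
Next, $H\prec(k^{-1}+\Delta t)^{1/2}$ and $hH'\prec(\Delta t)^{1/2}$. So with probability tending to one $|H|\le1/2$ at every step, and then
\[
\frac{hH'}{1+H}=hH'(1-H+H^2)+O_\prec\big(\Delta t\,(k^{-1/2}+\Delta t)\big).
\]
By \eqref{q2}, $\tr R^2=v-v'$ and $2\tr RR'=v'-v''$,
\[
\frac{h\E_m(H'-HH')}{\Delta t}=\frac{s''}\beta+hs'\Big(\frac1\beta-b+\frac{\kappa_4}k\sum_aR_{aa}^2\Big)-\kappa_4h^3\sum_aR_{aa}R'_{aa}+o(1).
\]
By \eqref{nonG} this equals $s''/\beta+h\gamma_0s'+o(1)$, and the term with $\gamma_0$ cancels the one in \eqref{det}. Moreover $h\E_mH'H^2=o(\Delta t)$. In case (S) this follows from the bounds on $H$ and $H'$, because $k^{-1}=h(\Delta t)^{1/2}$. In case (C) it follows from \eqref{q3} and $k^{-1}\theta^TR'\theta\to0$.

The leading random term is $hQ(R')/v$. By \eqref{q2} and \eqref{nonG}, its conditional covariance divided by $\Delta t$ is $\frac2\beta h^4\tr R'(\zeta)R'(\hat\zeta)+o(1)$. Along a convergent sequence this tends to the stated sum. Indeed, $\sum_j|h^2R_j'|$ is bounded, and $h^2R_j'$ is uniformly small for distant poles.

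Thus, up to negligible errors, the increments have conditional means and covariances $O(\Delta t)$ and fourth moments $O((\Delta t)^2)$. All the terms $o(1)$ above are bounded. The standard diffusion approximation gives tightness for each $w$, and Montel's theorem gives it jointly in $w$. The computed drift and covariance give \eqref{burg}.
\end{proof}

The poles of $s^n_t$ converge vaguely to those of $s_t$, and the latter move continuously. We label them continuously, in increasing order. For a finite set $I$ of labels, let $s^I(w)=s(w)-\sum_{j\in I}(w-y_j)^{-1}$.

\begin{proposition}\label{sde}
The poles of $s$ never collide. There are independent Brownian motions $B_i$ such that
\begin{equation}\label{ISDE}
dy_i=\sqrt{2/\beta}\,dB_i+s^{\{i\}}_t(y_i)\,dt .
\end{equation}
\end{proposition}

\begin{proof}
Let $f\in C_c^\infty(\R)$, and let $\tilde f$ be an almost analytic extension supported near $\R$. Then $\sum f(y_j)=-\pi^{-1}\int\bar\partial\tilde f(w)\,s(w)\,d^2w$. All terms of \eqref{burg} grow at most like a power of $1/|\Im w|$, so we may integrate the equation against $\bar\partial\tilde f$. If $I$ contains all poles in the support of $f$, we find that $\sum f(y_j)$ has drift
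\begin{equation}\label{lin}
\sum_{i<j,\ i,j\in I}\frac{f'(y_i)-f'(y_j)}{y_i-y_j}+\frac1\beta\sum_{i\in I}f''(y_i)+\sum_{i\in I}f'(y_i)s^I(y_i).
\end{equation}
The quotient is read as $f''(y_i)$ when $y_i=y_j$. The covariation of $\sum f(y_j)$ and $\sum\hat f(y_j)$ is $\frac2\beta\sum f'(y_j)\hat f'(y_j)\,dt$.

Start at a rational time, and let $I$ be the set of poles in a rational interval. Stop when a pole comes near an endpoint of the interval. Then \eqref{lin} applies to the power sums of $(y_i)_{i\in I}$. Let $q=|I|\ge2$ and $U=\sum_I(y_i-\bar y)^2$, where $\bar y$ is the mean. We get $d\langle U\rangle=(8/\beta)U\,dt$, so $U$ has no local time at $0$. On $\{U=0\}$ its drift is $(q-1)(q+2/\beta)>0$. By Tanaka's formula, $\{U=0\}$ has Lebesgue measure zero. Every collision is a zero of one of these countably many processes. So the collision times have measure zero.

While the poles in $I$ are distinct, they satisfy \eqref{ISDE}, by \eqref{lin}. Then $\sum_{i<j}\log(y_j-y_i)$ has drift
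\[
2\Big(1-\frac1\beta\Big)\sum_{i<j}\frac1{(y_i-y_j)^2}+\sum_{i<j}\frac{s^I(y_i)-s^I(y_j)}{y_i-y_j},
\]
which is locally bounded below. A continuous local martingale cannot tend to $-\infty$, so distinct poles stay distinct. Since every time is a limit of earlier times without collisions, there are no collisions at all. L\'evy's characterization gives the $B_i$.
\end{proof}

\section{Identification of the limit. Proof of Theorem \ref{main}(ii), (iii)}\label{seccomp}

Let $s$ be a limit as in Proposition \ref{mp}. Fix $N$, and put $g_t(w)=s_t(w)-\sum_{|j|\le N}\varphi(w-y_j)$. For $|i|\le N$, equation \eqref{ISDE} reads
\[
dy_i=\sqrt{2/\beta}\,dB_i+\sum_{j\ne i,\,|j|\le N}\varphi(y_i-y_j)\,dt+g_t(y_i)\,dt .
\]
We compare $y$ with an ordered solution $\tilde y$ of the same system, with the same $B_i$ but without the field $g$, and then let $N\to\infty$. In this section sums run over labels in $[-N,N]$ unless stated otherwise.

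Let $\chi>0$ be smooth and $\Phi'=\chi$. Put
\[
D^\pm=\sum_i\big(\Phi(y_i)-\Phi(\tilde y_i)\big)_\pm,\qquad y^\vartheta=\vartheta y+(1-\vartheta)\tilde y .
\]
With $r=x-x'$, and with $\chi[x,x,x']$ the second divided difference, put
\[
K(x,x')=\chi'(x)\varphi(r)+(\chi(x)-\chi(x'))\varphi'(r)=\chi'(x)\,(r\varphi(r))'-r^2\varphi'(r)\,\chi[x,x,x'] .
\]

\begin{lemma}\label{comp}
Suppose that up to a stopping time, for all $i$ and all $\vartheta\in[0,1]$,
\begin{equation}\label{Gam}
\frac1\beta\chi''(y_i^\vartheta)+\sum_{j\ne i}K(y_i^\vartheta,y_j^\vartheta)\le\Gamma\chi(y_i^\vartheta).
\end{equation}
Then, up to that time, the drift of $D^\pm$ is at most $\Gamma D^\pm+\sum_i\chi(y_i)|g(y_i)|$.
\end{lemma}

\begin{proof}
The differences $z_i=y_i-\tilde y_i$ are $C^1$ in time, and $D^+=\sum_i(z_i)_+\int_0^1\chi(y_i^\vartheta)\,d\vartheta$. So no local time appears. Apart from the terms with $g$, the drift of $D^+$ is the integral over $\vartheta\in[0,1]$ of
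\[
\sum_{i:\,z_i>0}\Big(\frac{z_i}\beta\chi''(y_i^\vartheta)+\sum_{j\ne i}\big[z_i\chi'(y_i^\vartheta)\varphi(y_i^\vartheta-y_j^\vartheta)+(z_i-z_j)\chi(y_i^\vartheta)\varphi'(y_i^\vartheta-y_j^\vartheta)\big]\Big).
\]
The function $\varphi'$ is even and negative. So the terms containing $z_j$ can only increase if we replace $z_j$ by $(z_j)_+$ and then sum over all $i$. After exchanging $i$ and $j$ in these terms, the coefficient of $(z_i)_+$ is the left side of \eqref{Gam}. The proof for $D^-$ is the same.
\end{proof}

We use the lemma on an interval $[t_0,t_1]$ with $\Gamma(t_1-t_0)\le1$. Suppose that, as $N\to\infty$,
\begin{equation}\label{small}
D^\pm(t_0)\to0,\qquad\int_{t_0}^{t_1}\sum_i\chi(y_i)|g(y_i)|\,dt\to0\qquad\text{in probability.}
\end{equation}
Then the maximal inequality for supermartingales shows that the supremum of $D^\pm$ up to the stopping time tends to zero in probability.

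The field $g$ is singular near $y_{\pm(N+1)}$, and we control it there as follows. In both cases $g$ is decreasing on $(y_{-N-1},y_{N+1})$. While this interval contains $0$, It\^o's formula for $\frac12\sum y_i^2$ gives
\begin{multline}\label{vir}
\sum_i|y_i||g(y_i)-g(0)|\,dt=-\frac12\,d\sum_iy_i^2+\sqrt{2/\beta}\sum_iy_i\,dB_i\\
+\Big(\frac{2N+1}\beta+\sum_{i<j}(y_i-y_j)\varphi(y_i-y_j)+g(0)\sum_iy_i\Big)dt .
\end{multline}
All the estimates below hold with probability tending to one as $N\to\infty$.

\subsection{The critical regime}

\noindent 1. \textsc{The limit configuration}. For real $x$ let $v_t(x)=s_t(x+\ii\pi)$, which is the limit of $v_m(\ell_m+x)-k+\frac12$. Let $\zeta_t$ be its inverse function. By \eqref{rig}, for all $u\in\Z$ and for $t$ in a bounded interval,
\begin{equation}\label{rig2}
\big\|\sup_{0<t'\le t}|\zeta_{t'}(u)-ut'|\big\|_{L^p}\le C_p\sqrt t .
\end{equation}
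By the Borel--Cantelli lemma, $v_t(x)\sim x/t$ as $|x|\to\infty$. The measures $\mu$ of \eqref{mu} converge weakly. Their limit has no atom at $0$ or $1$, since such an atom would make $v_t$ grow exponentially. Passing to the limit in the second identity of \eqref{mu}, we see that the counting functions $\cN-k$ converge. So we can choose the labels in such a way that
\[
\log\lambda_{k+j}(A_m)-\ell_m\to y_j(t),\qquad s_t(w)=\lim_{L\to\infty}\sum_{|j|\le L}\varphi(w-y_j(t)).
\]
In particular,
\begin{equation}\label{gC}
g(x)=\sum_{j<-N}\frac1{e^{x-y_j}-1}-\sum_{j>N}\frac1{e^{y_j-x}-1}.
\end{equation}

\noindent 2. \textsc{The finite system}. The $B_i$ extend continuously to time $0$. Let $\tilde y=y^N$ be the solution of \eqref{hyp} driven by them. Put $R_j=(1+e^{\tilde y_j-x})^{-1}$ and $\tilde v_t(x)=\sum_j(R_j-\frac12)$, and let $\tilde\zeta_t$ be the inverse of $\tilde v_t$. Differentiate in $x$ the identity
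\[
(R_i-R_j)\varphi(\tilde y_i-\tilde y_j)=(R_i-\tfrac12)(R_j-\tfrac12)-\tfrac14
\]
and sum over $i<j$. This gives $\sum_{i\ne j}R_i'\varphi(\tilde y_i-\tilde y_j)=\tilde v\tilde v'+\tilde v''/2$. Also $\partial\tilde\zeta/\partial\tilde y_j=R_j'/\tilde v'$ and $|\partial^2\tilde\zeta/\partial\tilde y_j^2|\le3R_j'/\tilde v'$. By It\^o's formula, $\tilde\zeta_t(u)$ has drift $u+O(1)$ and bounded diffusion coefficient. So \eqref{rig2} also holds for $\tilde\zeta_t(u)-\tilde\zeta_0(u)$, for $|u|\le N$, where
\[
\tilde\zeta_0(u)=\log\frac{N+\frac12+u}{N+\frac12-u}.
\]

\noindent 3. \textsc{Rigidity}. Let $\delta=N^{-1/10}$. By \eqref{rig2} and a union bound, $|\zeta_t(u)-ut|\le(N+|u|)^{1/100}$ for all $u\in\Z$ and $t\le\tau$. By Lemma \ref{count}(i), for $t\in[\delta,\tau]$ and $j\in\Z$,
\begin{equation}\label{rig3}
|y_j(t)-jt|\le C(N+|j|)^{1/100}.
\end{equation}
The same bound holds for $\tilde y_j$. Indeed, at $x=\tilde\zeta_t(j)$ both $\sum_{i\ge j}R_i$ and $\sum_{i\le j}(1-R_i)$ are at least $\frac12$, so $|\tilde y_j-\tilde\zeta_t(j)|\le\log(4N+2)$.

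At time $\delta$ a union bound gives more. Both $\zeta_\delta(u)$ and $\tilde\zeta_\delta(u)$ equal $u\delta+o(1)$, uniformly for $|u|\le2N^{9/10}$. By Lemma \ref{count}(ii), both $y_j(\delta)$ and $\tilde y_j(\delta)$ equal $j\delta+o(1)$, uniformly for $|j|\le N^{9/10}$.

\smallskip
\noindent 4. \textsc{Comparison}. Fix $\eps>0$, and take $M=N^{1/4}$ and $\chi(x)=1/\cosh(x/M)$. We apply Lemma \ref{comp} on $[\delta,\tau]$, with the solution $\tilde y\pm\eps$ in $D^\pm$. We have
\[
K(x,x')=\tfrac12\chi'(x)\operatorname{sgn}r+O\big(e^{-|r|/2}\chi(x)/M\big).
\]
By \eqref{rig3}, the left side of \eqref{Gam} is at most $i\chi'(y_i^\vartheta)+CN^{1/100}(\delta M)^{-1}\chi(y_i^\vartheta)$. The first term is nonpositive unless $|i|\le CN^{1/100}/\delta$. So \eqref{Gam} holds with $\Gamma=CN^{1/100}/(\delta M)\to0$.

We check \eqref{small}. Only labels $|j|>N^{9/10}$ contribute to $D^\pm(\delta)$, and for these $\chi\le e^{-\sqrt N}$. For $|i|\le N/2$, relations \eqref{gC} and \eqref{rig3} give $|g(y_i)|+|g(0)|\le e^{-\sqrt N}$. For $|i|>N/2$ we have $\chi(y_i)\le e^{-\sqrt N}$, while \eqref{vir} bounds $\int\sum_i|g(y_i)|\,dt$ by a power of $N$.

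Since $\eps$ is arbitrary, $y_j^N(\tau)\to y_j(\tau)$ in probability for each $j$. So the laws of $y^N(\tau)$ converge, and every subsequential limit of $(\log\lambda_{k+j}-\ell_n)_j$ has the limiting law. With \eqref{unf}, this proves Theorem \ref{main}(ii). \qed

\subsection{The sine regime}

We use the following case of Theorem 2.2 of \cite{LSY}. Let $V$ be a real diagonal $N'\times N'$ matrix with $\|V\|\le1$, and let $m_V(z)=(N')^{-1}\tr(V-z)^{-1}$. Let $\mathcal W$ be a GOE or GUE matrix with off-diagonal variance $1/N'$. Suppose that
\[
C^{-1}\le\Im m_V(E+\ii\eta)\le C\qquad\text{for }|E|\le G,\quad\eta_0\le\eta\le10 .
\]
Suppose also that, for a fixed $\eps>0$, we have $\eta_0\ge(N')^{\eps-1}$, $G\le(N')^{-\eps}$ and $(N')^\eps\eta_0\le\mathsf t\le(N')^{-\eps}G^2$. Then the correlation functions of $V+\sqrt{\mathsf t}\,\mathcal W$ at energy $0$, rescaled by $N'\rho_{\mathsf t}(0)$, converge to those of $\mathrm{Sine}_\beta$. Here $\rho_{\mathsf t}$ is the density of the free convolution of the spectral law of $V$ with the semicircle law of variance $\mathsf t$.

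Let $T=N^{1/20}$, $M=N^{1/10}$ and $L=N^{1/2}$. We work on $[-T,0]$, and label the poles so that $y_0(-T)$ is the first nonnegative one. Note that $-s_t$ is a Nevanlinna function whose measure is $\sum_{j\in\Z}\delta_{y_j(t)}$.

\smallskip
\noindent 1. \textsc{Rigidity}. Apply \eqref{LL} on a grid of mesh $1$, and use $|s'|\le|\Im s|/\Im w$. We get
\begin{equation}\label{LL2}
|s_t(w)+\ii\pi|\le C(\Im w)^{-3/4}\qquad\text{for }|\Re w|\le4N,\quad M\le\Im w\le N,\quad t\in[-T,0].
\end{equation}
At $t=-T$ this holds down to $\Im w=\sqrt T$. In particular, every subinterval of $[-4N,4N]$ of length $M$ contains $O(M)$ poles. Integrating $\Im s_t$ along the line $\Im w=L$ shows that every $[x,x']\subset[-3N,3N]$ contains $x'-x+O(NL^{-3/4}+L\log N)$ poles.

We must also check that the labels do not drift. Let $f$ be a smooth step from $0$ to $1$ on $[-L,L]$, and let $Z_t=\sum_{i\in\Z}(f(y_i)-\mathbf 1_{i\ge0})$. The first nonnegative pole has label $-Z_t+O(L)$. The drift of $Z$ is given by \eqref{lin} with $I=\{j:|y_j|\le2L\}$. Here $|I|\le CL$, and $|s^I|\le C$ on $[-L,L]$ by \eqref{LL2} at $w=\ii L$. So the drift is $O(1)$, and the quadratic variation grows at rate $O(1/L)$. Therefore $Z_t=O(L)$, and
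\begin{equation}\label{rig4}
|y_i(t)-i|\le CN^{2/3}\qquad\text{for }|i|\le2N,\quad t\in[-T,0].
\end{equation}

\noindent 2. \textsc{The field}. For $|w|\le N/2$ we have $|g'(w)|\le C|\Im s(\ii N)|/N\le C/N$. At $w=\ii N^{5/6}$, relations \eqref{LL2} and \eqref{rig4} give $\Re g(w)=O(N^{-1/6})$, because $\sum_j(w-j)^{-1}$ is purely imaginary. As $g(0)$ is real,
\begin{equation}\label{gS}
|g(w)|\le C\big(N^{-1/6}+|w|/N\big)\qquad\text{for }|w|\le N/2 .
\end{equation}
By \eqref{vir} and \eqref{rig4}, $\int\sum_i|y_i||g(y_i)-g(0)|\,dt\le CN^{8/3}$. Take $\chi(x)=M^2/(M^2+x^2)$, and treat separately the poles with $|y_i|\le N/2$ and the rest. We get
\[
\int_{-T}^0\sum_i\chi(y_i)|g(y_i)|\,dt\le CT\Big(MN^{-1/6}+\frac{M^2\log N}N\Big)+CM^2N^{-1/3}\to0 .
\]

\noindent 3. \textsc{Comparison}. Let $\tilde y_i(-T)=y_i(-T)$ for $|i|\le N$. Since $\chi(x)=M\Im(x-\ii M)^{-1}$ and $\varphi(r)=1/r$,
\[
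|K(x,x')|=|\chi[x,x,x']|\le\frac{\chi(x)}{M|x'-\ii M|}.
\]
Moreover,
\[
\sum_j\frac1{|y_j^\vartheta-\ii M|}\le\sum_j\frac1{|y_j-\ii M|}+\frac{D^++D^-}{M^2}\le C\log N+\frac{D^++D^-}{M^2}.
\]
So, until $D^++D^-$ reaches $1$, condition \eqref{Gam} holds with $\Gamma=C\log N/M=o(1/T)$. By Lemma \ref{comp}, $D^+(0)+D^-(0)\to0$ in probability. Hence the point process $\{\tilde y_i(0)\}$ converges to $\{y_i(0)\}$ as $N\to\infty$.

\smallskip
\noindent 4. \textsc{Relaxation}. Let $N'=2N+1$, $V=\diag(y_i(-T))/N'$ and $\mathsf t=T/N'$. Given the past up to time $-T$, the vector $\tilde y(0)/N'$ has the law of the spectrum of $V+\sqrt{\mathsf t}\,\mathcal W$. We have $m_V(z)=(g_{-T}-s_{-T})(N'z)$. By \eqref{LL2} and \eqref{gS}, the hypothesis on $\Im m_V$ holds with $\eta_0=\sqrt T/N'$ and $G=N^{-1/10}$, for $\eta$ below a small constant. For larger $\eta$ it holds because $\|V\|\le1$.

The same bounds give $m_V=\ii\pi+o(1)$ on the disc $|z-\ii\pi\mathsf t|\le\mathsf t$. By Rouch\'e's theorem, the unique solution of the subordination equation $z=\mathsf t\,m_V(z)$ in the upper half plane is $z=\mathsf t(\ii\pi+o(1))$. Hence $\rho_{\mathsf t}(0)=\Im z/(\pi\mathsf t)\to1$.

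The law of $\mathrm{Sine}_\beta$ is determined by its correlation functions. So $\{\tilde y_i(0)\}$ converges in distribution to $\mathrm{Sine}_\beta$, and by Step 3 this is the law of $\{y_i(0)\}$. Thus every subsequential limit of $\{(\log\lambda_j-\ell_n)/\tau_n\}$ is $\mathrm{Sine}_\beta$. With \eqref{unf}, this proves Theorem \ref{main}(iii). \qed

\end{document}
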